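\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\g}{\mathrm{g}}
\newcommand{\qq}{\sim_{\QQ}}
\newcommand{\mult}{\operatorname{mult}}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\numberwithin{equation}{subsection}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{examples}[subsection]{Examples}

\title[Rationality of Fano threefolds of large genus]{Rationality of Fano threefolds of large genus over non-closed fields}
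\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Over any field of characteristic zero, a Fano threefold with canonical singularities and of genus at least $18$ is rational as soon as it has a smooth rational point. The bound is sharp.
\end{abstract}
\maketitle

\section{Introduction}
Let $\kk$ be a field of characteristic $0$. A normal geometrically irreducible projective variety $X$ over $\kk$ is a \emph{Fano} (resp.\ \emph{weak Fano}) variety if $-K_X$ is an ample (resp.\ nef and big) $\QQ$-Cartier divisor. The minimal model program over $\kk$ produces such varieties, usually singular ones, and one would like to know which of them are rational over $\kk$. For surfaces there is a classical numerical criterion: a del Pezzo surface of degree $\ge5$ with a $\kk$-point is $\kk$-rational, and this fails in degree $4$ (see \cite[\S4]{Isk}). For threefolds over non-closed fields, criteria have been obtained family by family, mostly in the smooth case \cite{HT}, \cite{BW}, \cite{KP1}, \cite{KP2}; see \cite{CTZ} for singular real cubics. Singular Fano threefolds are not classified, and the known general rationality theorems for them, such as \cite{Pr04}, \cite{PCS}, \cite{Cil}, concern algebraically closed fields.

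The \emph{genus} of a weak Fano threefold $X$ is $\g(X):=h^0(X,-K_X)-2$. We prove a three-dimensional analogue of the criterion for surfaces. There are no restrictions on the Picard number or on the Gorenstein index.

\begin{theorem}\label{thm:main}
Let $X$ be a weak Fano threefold over $\kk$ with canonical singularities and $\g(X)\ge18$. Then $X$ is $\kk$-rational if and only if it has a smooth $\kk$-point.
\end{theorem}

The condition $\g(X)\ge 18$ holds if $-K_X^3>40$. If $X$ is Gorenstein, it is equivalent to $-K_X^3>32$ (see \ref{ss:RR}). The bound is optimal, since there are non-rational smooth real Fano threefolds of genus $17$ with real points (see \ref{ex}). We do not claim that it is optimal for $\kk=\CC$, where Gorenstein threefolds of genus $\ge17$ are rational by a theorem of Ciliberto \cite{Cil}. However, applied over function fields, the theorem also has consequences for complex varieties.

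\begin{corollary}\label{cor:main}
Let $\kk=\CC$.
\begin{enumerate}
\item A fourfold fibered over a curve $C$, whose generic fiber is a canonical weak Fano threefold of genus $\ge18$, is birational to $C\times\PP^3$.
\item A faithful action of a finite group on a canonical weak Fano threefold of genus $\ge18$ which fixes a smooth point is stably linearizable.
\end{enumerate}
\end{corollary}

Section~\ref{sec:prel} collects auxiliary facts. In Section~\ref{sec:constr} we attach a Mori fiber space to a linear system that is strictly smaller than $-K$. Section~\ref{sec:fib} contains estimates for conic bundles and del Pezzo fibrations. In Section~\ref{sec:Gor} these tools are applied to anticanonical divisors with a triple point, which settles the Gorenstein case. The general case is reduced to it in Section~\ref{sec:gen}.

\section{Preliminaries}\label{sec:prel}
\subsection{Notation}
Varieties, divisors and maps are defined over $\kk$ unless we pass to $\bar\kk$ explicitly. The words rational, prime, $\QQ$-factorial and Picard number refer to $\kk$. For the minimal model program (MMP) over $\kk$ see \cite{Pr21}.
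\begin{itemize}
\item For a linear system $\HH$ we put $h^0(\HH):=\dim\HH+1$. It is \emph{mobile} if it has positive dimension and no fixed components.
\item $\HH_Z$ and $D_Z$ are the birational transforms of $\HH$ and $D$ on a model $Z$.
\item A linear system is \emph{composed with a pencil} if it maps the variety onto a curve. Our varieties are geometrically rationally connected. So over $\bar\kk$ the mobile part is then equivalent to $wF$, where $F$ is an irreducible general member of a pencil and $w\ge h^0(\HH)-1$.
\item A \emph{birational contraction} is a birational map whose inverse contracts no divisors.
\item A \emph{fibration} is a morphism with connected fibers onto a normal projective variety of smaller dimension. A prime divisor is \emph{horizontal} if it dominates the base and \emph{vertical} otherwise.
\item Mori fiber spaces are terminal and $\QQ$-factorial.
\end{itemize}

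\subsection{The ground field}\label{ss:field}
The ``only if'' part of Theorem~\ref{thm:main} is obvious. Let $X$ have a smooth $\kk$-point. Apply the specialization theorem of Kontsevich and Tschinkel \cite{KT} to the constant family over $\kk[[u]]$ given by a resolution of $X$. It shows that $X$ is rational over $\kk$ if it is rational over $\kk((u))$. Over the latter field, \'etale coordinates at our point take all values in a small $u$-adic ball, and this ball is a product of uncountable sets. Thus, after replacing $\kk$ with $\kk((u))$, we may assume:
\begin{itemize}
\item[$(*)$] $X(\kk)$ is not contained in a countable union of proper closed subsets of $X_{\bar\kk}$.
\end{itemize}
This property passes to all varieties rationally dominated by $X$. From now on, until the end of the proof of Theorem~\ref{thm:main}, all threefolds are assumed to satisfy~$(*)$.

\subsection{Riemann--Roch}\label{ss:RR}
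For a canonical weak Fano threefold $X$, the orbifold Riemann--Roch formula \cite{Reid} and the Kawamata--Viehweg vanishing give
\[
h^0(-K_X)=-\frac12K_X^3+3-\sum\frac{b(r-b)}{2r}.
\]
The sum runs over the basket of $X$ and is empty if $X$ is Gorenstein. In particular, $h^0(-K_X)\ge20$ implies $-K_X^3\ge34$. One has $\sum(r-1/r)\le24$ by \cite{KMMT}, and $b(r-b)/2r\le(r-1/r)/6$. Hence $-K_X^3>40$ implies $h^0(-K_X)\ge20$.

\begin{lemma}[{\cite[Lemma 5.1]{Ka88}, \cite{Ka92}}]\label{lem:Kaw}
Let $P$ be a threefold terminal point of index $r$. Then $rD$ is Cartier at $P$ for every $\QQ$-Cartier Weil divisor $D$. If $r>1$, there is an exceptional divisor over $P$ with discrepancy $1/r$.
\end{lemma}

A $\QQ$-Cartier mobile system $\HH$ which is not Cartier at $P$ has multiplicity $\ge1/r$ along this divisor. So $\HH$ is Cartier whenever the pair $(Z,\HH)$ is terminal and $Z$ is $\QQ$-factorial.

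\begin{proposition}\label{prop:Fano}
Let $Z$ be a terminal Fano threefold and let $H$ be a Cartier divisor with $h^0(H)\ge10$ and $-K_Z\equiv\lambda H$, $\lambda>1$. Then $Z$ is rational.
\end{proposition}
\begin{proof}
Let $Z$ be Gorenstein. Then it is a form of $\PP^3$, a form of a quadric, or a del Pezzo threefold with $H$ very ample and $H^3=h^0(H)-2\ge8$ (see \cite{Fuj}). The first two cases are clear. In the third one, take a general pencil of hyperplane sections through a general $\kk$-point. Its generic member is a del Pezzo surface of degree $\ge 8$ with a rational point, so $Z$ is rational.

Let $Z$ be non-Gorenstein. By \cite{Sano} (see also \cite{CF}), either $Z_{\bar\kk}\simeq\PP(1,1,1,2)$, or $Z_{\bar\kk}$ is one of the hypersurfaces
\[
Z_3\subset\PP(1,1,1,1,i),\quad Z_4\subset\PP(1,1,1,2,i),\quad Z_6\subset\PP(1,1,2,3,i)
\]
with $H=\OO(i)$, $i\ge2$. The class $\OO(1)$ is an integral combination of $K_Z$ and $H$. So its graded ring is defined over $\kk$, and $Z$ has the same description over $\kk$. For the three hypersurfaces we have $h^0(H)=2+di(i+1)/2$ with $d=3,2,1$, whence $i\ge2,3,4$, respectively. Thus the equation has degree $\le1$ in the last variable. This variable does occur, for otherwise $Z$ is a cone with non-canonical vertex. Hence $Z$ is rational.
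\end{proof}

We need two facts on surfaces. If $\pi\colon\tilde B\to B$ is the minimal resolution of a klt surface, then $-K_{\tilde B}$ is the sum of $-\pi^*K_B$ and an effective $\QQ$-divisor.

\begin{lemma}\label{lem:surf1}
Let $B$ be a geometrically rational projective klt surface with a smooth $\kk$-point. Assume that $-2K_B\cdot\Gamma\ge\sqrt{17\,\Gamma^2}$ for all ample $\Gamma$. Then $B$ is rational.
\end{lemma}
\begin{proof}
By continuity the inequality holds for nef $\QQ$-divisors. Let $\tilde B\to B_0$ be the outcome of the MMP. Let $\Gamma_0$ be nef on $B_0$, let $\tilde\Gamma$ be its pull-back, and put $\Gamma:=\pi_*\tilde\Gamma$. Then $\Gamma$ is nef, $\Gamma^2\ge\Gamma_0^2$, and $-K_B\cdot\Gamma\le-K_{B_0}\cdot\Gamma_0$. So the inequality holds on $B_0$. By \cite[\S4]{Isk} it suffices to show that $K_{B_0}^2\ge5$. If $B_0$ is a del Pezzo surface, take $\Gamma_0=-K_{B_0}$.

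Otherwise $B_0$ is a conic bundle over $\PP^1$ of Picard number $2$. We may assume that it has no sections. Let $\ell$ be a fiber, and put $\delta:=8-K_{B_0}^2\ge0$ and $A:=-K_{B_0/\PP^1}$. Then $A^2=-\delta$ and $A\cdot\ell=2$. A horizontal prime curve has class $C\equiv aA+b\ell$ with $a\ge1$. By the Hurwitz formula
\[
0\le(C-A)\cdot C=(a-a^2)\delta+(4a-2)b,
\]
so $b\ge0$. Put $\Gamma_0:=A+\frac\delta2\ell$. Since $\Gamma_0\cdot C=2b$, this divisor is nef. We have $-K_{B_0}\cdot\Gamma_0=4$ and $\Gamma_0^2=\delta$. Hence $17\delta\le64$, that is, $\delta\le3$.
\end{proof}

\begin{lemma}\label{lem:surf2}
Let $B$ be a rational projective klt surface over $\bar\kk$. Let $\LL$ be a mobile system such that $-K_B-\LL$ is pseudoeffective and $h^0(\LL)\ge11$. Then $\LL$ has a subsystem of codimension $\le3$ composed with a pencil.
\end{lemma}
\begin{proof}
The assumptions pass to $\tilde B$ and then to a minimal model $B_0$, which is $\PP^2$ or $\FF_m$. On $B_0$ pseudoeffective integral classes are effective. So $\LL$, up to a fixed divisor, is a subsystem of $|-K_{B_0}|$. As $h^0(\LL)\ge11$, we have $B_0=\FF_m$ with $m\ge5$. The divisors $2\Sigma+\ell_1+\dots+\ell_{m+2}$, where $\Sigma$ is the negative section and the $\ell_i$ are fibers, form a subsystem of codimension $3$ in $|-K_{\FF_m}|$.
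\end{proof}

\section{Main construction}\label{sec:constr}
The construction of this section is a variant of Alexeev's \cite{Al}. We follow the form given to it in \cite[\S4]{Pr22}, where an extraction at the canonical threshold is followed by an MMP, and divisibility of the canonical class of the resulting fibers is used to prove rationality.

\subsection{}\label{ss:adm}
A \emph{mobile boundary} is a non-negative rational combination of mobile linear systems. We call a normal $\QQ$-factorial projective threefold $Z$ \emph{admissible} if $-K_Z$ is big and there is a mobile boundary $\Theta$ such that $(Z,\Theta)$ is canonical and $K_Z+\Theta\qq0$. For example, a $\QQ$-factorial canonical weak Fano threefold is admissible, with $\Theta=\frac1m|-mK_Z|$. A $\QQ$-factorial birational contraction of an admissible threefold is admissible.

Replacing each linear system in $\Theta$ by an average of many general members, we get a klt pair. So $Z$ is of Fano type. By \cite[Corollaries 1.3.2 and 1.4.3]{BCHM}, one can run the $D$-MMP on $Z$ for any divisor $D$, nef divisors on $Z$ are semiample, and any finite set of divisors with discrepancy $0$ with respect to $(Z,\Theta)$ can be extracted.

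\begin{lemma}\label{lem:MMP}
Let $W$ be admissible with boundary $\Theta$, let $\HH$ be a mobile system with $|-K_W-\HH|\ne\varnothing$, and let $\lambda\ge1$ be rational. Assume that $-K_W-\lambda\HH$ is $\QQ$-linearly equivalent to a non-zero effective $\QQ$-divisor. Then $W$ is birational to an admissible Mori fiber space $Z\to B$ such that $|-K_Z-\HH_Z|\ne\varnothing$ and $-K_Z-\lambda\HH_Z$ is relatively ample. Moreover, the pairs $(W,\Theta)$ and $(Z,\Theta_Z)$ are crepant birational.
\end{lemma}
\begin{proof}
The $(K_W+\lambda\HH)$-MMP ends with a fibration $W'\to B'$ on which $-K_{W'}-\lambda\HH_{W'}$ is relatively ample. The threefold $W'$ is admissible, hence canonical. Let $W''\to W'$ be its $\QQ$-factorial crepant terminalization. The extracted divisors have discrepancy $0$ with respect to $(W',\Theta_{W'})$ as well, so $W''$ is admissible. For $t\ge0$ the divisor $-K_{W''}-t\HH_{W''}$ is the sum of the pull-back of $-K_{W'}-t\HH_{W'}$ and an effective divisor. Hence $|-K_{W''}-\HH_{W''}|\ne\varnothing$, and $-K_{W''}-\lambda\HH_{W''}$ is big over $B'$. These properties are preserved by the $K$-MMP over $B'$, which ends with the desired $Z\to B$.
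\end{proof}

\begin{proposition}\label{prop:constr}
Let $W$ be admissible and let $-K_W\sim\HH+G$, where $\HH$ is mobile and $G$ is a non-zero effective integral divisor. Then $W$ is birational to an admissible Mori fiber space $Z\to B$ such that $-K_Z\sim\HH_Z+G'$ with $G'$ effective and relatively ample. Moreover, one can achieve either one of the following.
\begin{enumerate}
\item If $B$ is a point, then the pair $(Z,\HH_Z)$ is terminal.
\item Provided that $W$ is terminal Gorenstein and $|-K_W|$ is base point free: the map $W\dashrightarrow Z$ is a birational contraction, $G'=G_Z$, and if $B$ is a point, then $\HH_Z$ is Cartier.
\end{enumerate}
\end{proposition}
\begin{proof}
For (ii) we use the boundary $\Theta=|-K_W|$ throughout. The pair $(W,\Theta)$ is terminal. So every divisor with discrepancy $\le0$ with respect to it is a divisor on $W$, and all the models below are birational contractions of $W$.

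Apply Lemma~\ref{lem:MMP} with $\lambda=1$. Suppose that $B$ is a point and the last condition fails. Write $-K_Z\qq\lambda\HH_Z$, where now $\lambda>1$. We claim that there is an extraction $\sigma\colon W_1\to Z$ of a prime divisor $R$ such that $W_1$ is admissible and
\[
K_{W_1}\qq\sigma^*K_Z+\alpha R,\qquad \HH_{W_1}\qq\sigma^*\HH_Z-\beta R,\qquad \beta\ge\alpha>0.
\]
In case (i), let $c\le1$ be the canonical threshold of $(Z,\HH_Z)$ and let $R$ compute it. Then $\alpha=c\beta$. The mobile boundary $c\HH_Z+\frac{1-c/\lambda}{m}|-mK_Z|$ shows that $R$ can be extracted and that $W_1$ is admissible. In case (ii), take a point where $\HH_Z$ is not Cartier, and let $R$ be the Galois orbit of the divisor from Lemma~\ref{lem:Kaw}. Both $\HH_Z$ and $\Theta_Z$ have multiplicity $\ge1/r=\alpha$ along $R$. So $R$ is a divisor on $W$, it can be extracted, and $W_1$ is a birational contraction of $W$. The claim is proved.

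Now $|-K_{W_1}-\HH_{W_1}|\ne\varnothing$ and $-K_{W_1}-\lambda\HH_{W_1}\qq(\lambda\beta-\alpha)R$. Lemma~\ref{lem:MMP} gives a new Mori fiber space. Either its base has positive dimension, or it is a Fano threefold with a strictly larger $\lambda$. Terminal Fano threefolds have bounded degree and Gorenstein index \cite{KMMT}. Therefore $\lambda=(-K_Z)^3/(K_Z^2\cdot\HH_Z)$ takes only finitely many values greater than $1$, and the process stops.
\end{proof}

\begin{lemma}\label{lem:fiber}
In the situation of Proposition~\ref{prop:constr}, assume that $Z$ is not rational, $\dim B=1$, and $\HH$ is not composed with a pencil. Then $B\simeq\PP^1$, and the generic fiber is a smooth quadric $Q\subset\PP^3_\KK$ without points over $\KK:=\kk(B)$. The horizontal part of $G'$ is a prime divisor cutting out a plane section of $Q$.
\end{lemma}
\begin{proof}
We have $B\simeq\PP^1$ by $(*)$. The generic fiber is a smooth del Pezzo surface on which $-K\equiv\lambda\HH$ with $\lambda>1$. So it is a form of $\PP^2$ with a divisor of degree $1$ or $2$, or a form of $\PP^1\times\PP^1$ on which $\HH$ and $G'$ have bidegree $(1,1)$. It is not $\KK$-rational, so it is a quadric without points. Every plane section of such a quadric is a smooth conic.
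\end{proof}

\section{Fibrations on admissible threefolds}\label{sec:fib}
In \ref{ss:conic}--\ref{lem:quadric}, $Z$ is a terminal admissible threefold with boundary $\Theta$, and $f\colon Z\to B$ is a fibration, not necessarily extremal.

\subsection{}\label{ss:conic}
Let $\dim B=2$. The surface $B$ is geometrically rational, and it is klt by \cite[Theorem 0.2]{Am}. A general fiber $\ell$ is a smooth conic. Let $\Gamma\subset B$ be a general member of a very ample linear system and put $T:=f^{-1}(\Gamma)$. This is a smooth surface, birationally ruled over $\Gamma_{\bar\kk}$. Hence $K_T^2\le8(1-g(\Gamma))=-4(K_B+\Gamma)\cdot\Gamma$. By adjunction we get the familiar estimate
\begin{equation}\label{eq:T}
(-K_Z|_T)^2=K_T^2+4\Gamma^2\le-4K_B\cdot\Gamma.
\end{equation}
The divisor $-K_Z|_T$ is nef, because $\Theta|_T$ has no base curves.

\begin{proposition}\label{prop:conic}
Let $\dim B=2$.
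\begin{enumerate}
\item If $h^0(-K_Z)\ge20$, then $B$ is rational. In this case $Z$ is rational whenever $f$ has a rational section.
\item Let $-K_Z\sim N+L$, where $N$ is a horizontal prime divisor and $L$ is effective and vertical. Let $\LL$ be the system on $B$ corresponding to the mobile part of $|L|$. Then $-K_B-\LL$ is pseudoeffective.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Since $-K_Z\qq\Theta$, the $(-K_Z)$-MMP contracts no divisors. It ends with a canonical weak Fano threefold $Z^+$, and $-K_{Z^+}^3\ge34$ by \ref{ss:RR}. Let $P$ be the pull-back of $-K_{Z^+}$ to a common resolution. The pull-back of $-K_Z$ is the sum of $P$ and an effective divisor exceptional over $Z$. Denote the pull-back of $T$ by the same letter. Then $P\cdot T^2=2\Gamma^2$. Also $P^2\cdot T\le(-K_Z|_T)^2$, because both $P|_T$ and $-K_Z|_T$ are nef. The Hodge index inequality and \eqref{eq:T} yield
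\[
68\,\Gamma^2\le(P^3)(P\cdot T^2)\le(P^2\cdot T)^2\le(-4K_B\cdot\Gamma)^2.
\]
As $-K_B\cdot\Gamma\ge0$, Lemma~\ref{lem:surf1} applies.

(ii) The curve $C:=N|_T$ is reduced and finite of degree $2$ over $\Gamma$. We have $K_T+C\sim(T-L)|_T$. By the Hurwitz formula
\[
2(K_B+\Gamma)\cdot\Gamma\le(K_T+C)\cdot C\le2\Gamma^2-2\LL\cdot\Gamma.
\]
Thus $(-K_B-\LL)\cdot\Gamma\ge0$ for every ample $\Gamma$.
\end{proof}

Now let $B=\PP^1$. Denote by $F$ a general fiber, and by $Z_\eta$ the generic fiber, a smooth surface over $\KK=\kk(\PP^1)$.

\begin{lemma}\label{lem:conn}
Let $D\in|-K_Z-tF|$ and $0<c\le1$. If the pair $(Z,\,cD+(1-c)\Theta)$ is log canonical along $Z_\eta$, then $ct\le2$.
\end{lemma}
\begin{proof}
Assume that $ct>2$. Replace $\Theta$ by a general klt boundary as in \ref{ss:adm}. Decreasing $c$ slightly, we may assume that $c<1$ and that the pair is klt along $Z_\eta$. Write $-K_Z\qq A+R$ with $A$ ample and $R$ effective. For distinct fibers $F'$, $F''$ and small $\epsilon>0$ put
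\[
\Xi:=cD+\tfrac{ct}2(F'+F'')+(1-c-\epsilon)\Theta+\epsilon R.
\]
Then $-(K_Z+\Xi)\qq\epsilon A$ is ample. The non-klt locus of $(Z,\Xi)$ contains $F'$ and $F''$ and does not dominate $\PP^1$. This contradicts the connectedness theorem \cite[Theorem 17.4]{FA}.
\end{proof}

\begin{lemma}\label{lem:quadric}
Assume that $Z_\eta$ has a birational morphism onto a smooth quadric $Q\subset\PP^3_\KK$ without $\KK$-points. Let $N\subset Z$ be a prime divisor whose image $N_Q$ is a plane section. Put $L:=-K_Z-N$ and write
\[
f_*\OO_Z(L)=\OO(e_1)\oplus\dots\oplus\OO(e_s),\qquad e_1\ge\dots\ge e_s.
\]
Then $s\le4$, $e_1\le4$, and $e_i\le2$ for $i\ge2$. In particular, $h^0(L)\le14$. If $h^0(N)\ge2$, then $e_1\le2$.
\end{lemma}
\begin{proof}
We have $s\le4$ because $H^0(Z_\eta,L)\subset H^0(Q,\OO(1))$. Let $D\in|-K_Z-tF|$ be a divisor whose image on $Q$ is a sum $C_1+C_2$ of two plane sections. These are smooth conics without $\KK$-points. The pair in Lemma~\ref{lem:conn} has trivial log canonical class, so its log canonicity can be checked on $Q$.

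If $C_1\ne C_2$, then $C_1\cap C_2$ has length $2$ and no $\KK$-points, so it is reduced. Lemma~\ref{lem:conn} with $c=1$ gives $t\le2$. Let $C_1=C_2$. The divisor $\frac12\Theta_Q|_{C_1}$ has degree $2$, and all closed points of $C_1$ have degree $\ge2$. So its coefficients are at most $1$, and $(Q,C_1+\frac12\Theta_Q)$ is log canonical by inversion of adjunction. Taking $c=1/2$, we get $t\le4$.

Apply this to $D=N+L'$ with $L'\in|L-tF|$. We obtain $e_1\le4$, and we see that every member of $|L-3F|$ has image $N_Q$. Hence at most one $e_i$ exceeds $2$. Finally, let $N'\ne N$ be another member of $|N|$. It does not contain $N$, so its image differs from $N_Q$. Applying the above to $D=N'+L'$, we get $|L-3F|=\varnothing$.
\end{proof}

Jiang and Zou \cite[Theorem 4.2]{JZ} proved that the complete system $|-mK_X|$ on a terminal weak Fano threefold is not composed with a pencil if $h^0(-mK_X)>12m+1$. We need a version for subsystems. A weaker constant suffices, and the proof follows the same general scheme.

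\begin{proposition}\label{prop:pencil}
Let $X$ be admissible. Then no subsystem of $|-K_{X_{\bar\kk}}|$ with $h^0\ge17$ is composed with a pencil.
\end{proposition}
\begin{proof}
Passing to a small $\QQ$-factorialization of $X_{\bar\kk}$, we may assume that $\kk=\bar\kk$. Suppose that $|-K_X-16F|\ne\varnothing$, where $F$ is an irreducible general member of a pencil. Apply Proposition~\ref{prop:constr}(i) to the system $\HH$ of sums of $15$ members of this pencil. We get a Mori fiber space $f\colon Z\to B$ and a divisor $D\in|-K_Z-15F|$, where we write $F$ for $F_Z$.

First we show that the pencil has no base points on $Z$. If $B$ is a point, then the pencil has a base curve, and so $(Z,\HH_Z)$ is not terminal. Thus $\dim B>0$. A general fiber of $f$ has Fano index $\le3$, so $F$ is vertical. If $\dim B=1$, we are done.

Let $\dim B=2$. Then $B$ has Du Val singularities \cite[Theorem 1.2.7]{MP}. Put $F_B:=f(F)$. Since $-K_Z|_T$ is nef, \eqref{eq:T} gives $30F_B\cdot\Gamma\le-4K_B\cdot\Gamma$. So on the minimal resolution of $B$ we can write
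\[
-K_{\tilde B}\equiv\tfrac{15}2\tilde F+R,
\]
where $\tilde F$ is the transform of $F_B$ and $R$ is pseudoeffective. By adjunction $-K_{\tilde B}\cdot\tilde F\le\tilde F^2+2$. Hence $\tilde F^2=0$ and $R\cdot\tilde F\le2$. If a $(-2)$-curve $C$ meets $\tilde F$, then its coefficient in the negative part of the Zariski decomposition of $R$ is at most $2$. This gives $0=-K_{\tilde B}\cdot C\ge\frac{15}2-4$, which is absurd. So the pencil is base point free on $B$, and hence on $Z$.

Now $F$ is a general fiber of a fibration $Z\to\PP^1$. It is a smooth surface and $-K_F\qq\Theta|_F$ is nef and big. By Lemma~\ref{lem:conn} the pair $(F,\frac17D+\frac67\Theta)$ is not log canonical. Contract $F$ to a surface $S\in\{\PP^2,\FF_0,\FF_2\}$ and keep the notation $D$, $\Theta$ for the images. Then $(S,\Theta)$ is canonical, and $(S,\frac17D+\frac67\Theta)$ is not log canonical at some point $o$. We have $\mult_o\Theta\le1$ and $\mult_oD\le\mu$, where $(\mu,K_S^2)=(3,9)$ or $(6,8)$.

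By \cite[Theorem 6.40]{KSC} there is a monomial valuation $v$ with weights $(1,a)$, $a\ge1$, in suitable local coordinates at $o$, such that $\frac17v(D)+\frac67v(\Theta)>1+a$. Put $x:=v(D)/a\in[0,\mu]$ and $y:=v(\Theta)/a\in[0,1]$. Since $axy\le D\cdot\Theta=K_S^2$, we obtain
\[
\frac x7+\frac{6y}7-1-\frac{xy}{K_S^2}>0.
\]
The left hand side is affine in each variable and is negative at the four vertices of $[0,\mu]\times[0,1]$, a contradiction.
\end{proof}

\section{Gorenstein threefolds}\label{sec:Gor}
\begin{proposition}\label{prop:Gor}
Let $X$ be a canonical Gorenstein weak Fano threefold satisfying $(*)$, with $h^0(-K_X)\ge20$. Then $X$ is rational.
\end{proposition}
\begin{proof}
Suppose the contrary. We may assume that $X$ is terminal and $\QQ$-factorial. Let $\bar X$ be its anticanonical model. We have $-K_X^3\ge34$. The system $|-K_X|$ is base point free, because base points occur only in degree $\le22$ \cite{JR}.

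\subsection{}
Suppose that $|-K_{\bar X}|$ does not embed $\bar X$ as an intersection of quadrics. By \cite[Theorems 1.5 and 1.6]{PCS}, $\bar X_{\bar\kk}$ is then the anticanonical model of a threefold with canonical singularities of one of two kinds:
\begin{itemize}
\item a double cover of the scroll $\FF(d_1,d_2,d_3)$ branched in a divisor of class $4M+2(2-\sum d_i)\Phi$;
\item a divisor of class $3M+(2-\sum d_i)\Phi$ in the scroll $\FF(d_1,d_2,d_3,d_4)$.
\end{itemize}
Here $d_1\ge d_2\ge\cdots$, $M$ is the tautological class, and $\Phi$ is a fiber. In degree $\ge34$ all the entries in the lists of \cite{PCS} have $d_2\ge5$.

The image of the scroll under $|M|$ is the anticanonical image of $X$ in the first case, and the intersection of all quadrics containing this image in the second. Its ruling is unique, and the base is $\PP^1$ by $(*)$. Vector bundles on $\PP^1$ split over $\kk$, so the same description holds over $\kk$. Let $z$ be the last fiber coordinate. In the equation of the divisor, a monomial divisible by $z^2$ would have a coefficient of degree at most $4-2d_2$, resp.\ $2-d_2$. These numbers are negative, so the equation is linear in $z$. It involves $z$, for otherwise a general fiber is a cone with a non-Du Val vertex. Solving for $z$, we see that $X$ is rational.

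\subsection{}\label{ss:point}
Thus $\bar X$ is an intersection of quadrics. It is not covered by lines, since a covering family of rational curves on a canonical threefold has anticanonical degree $\ge2$.

The class group of $X_{\bar\kk}$ is countable. So by $(*)$ we can choose a smooth point $p\in X(\kk)$ which does not lie on a line of $\bar X$ and has the following property. For every non-empty complete linear system on $X_{\bar\kk}$, the point $p$ is not a base point, the associated map onto its image is smooth at $p$, and the image of $p$ is a smooth point. In particular, if the image has dimension $m$, then being singular at $p$ imposes $m+1$ conditions on the system.

Let $Y\to X$ be the blowup of $p$ and let $E\simeq\PP^2$ be the exceptional divisor. As in \cite[\S5]{Cil}, the system $|-K_Y|$ is base point free. Indeed, the quadrics through $\bar X$ cut out cones with vertex $p$ on the projective tangent space at $p$, and these cones have no common line. So the tangent space meets $\bar X$ only at $p$, and the tangent hyperplane sections cut out a base point free system of conics on $E$. Since $-K_Y^3=-K_X^3-8>0$, the threefold $Y$ is admissible. The divisor $-K_Y-E$ is big, because $-K_X^3>27$.

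Let $\Lambda_j\subset H^0(X,-K_X)$ be the space of sections vanishing to order $\ge j$ at $p$. Thus $\Lambda_j=H^0(Y,-K_Y-(j-2)E)$, and
\begin{equation}\label{eq:n}
n:=\dim\Lambda_3\ge h^0(-K_X)-10\ge10.
\end{equation}

\subsection{}\label{ss:nopencil}
We claim that \emph{no subsystem of $|-K_{X_{\bar\kk}}|$ with $h^0\ge n$ is composed with a pencil}. Otherwise $-K_X-(n-1)F$ is effective, where $F$ is an irreducible general member of a pencil. An irreducible surface of degree $\le3$ is covered by lines or is a cubic in $\PP^3$. So the image of $F$ in $\bar X$ has degree $\ge4$. Hence
\[
4(n-1)\le-K_X^3=2h^0(-K_X)-6\le2n+14,
\]
which contradicts \eqref{eq:n}.

\subsection{}\label{ss:transfer}
Let $\HH$ be the mobile part of $|-K_Y-E|$, and let $G$ be the sum of $E$ and the fixed part. Proposition~\ref{prop:constr}(ii) gives a birational contraction $Y\dashrightarrow Z$ and a Mori fiber space $f\colon Z\to B$ with $G_Z$ relatively ample. By Proposition~\ref{prop:Fano} we have $\dim B>0$.

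Suppose that $E_Z$ is not horizontal, that is, it is vertical or zero. Then $f$ can be transferred to a small modification of $X$, as follows. Let $\ell$ be a general fiber of $f$ if $\dim B=2$, and a general very ample curve on a general fiber if $\dim B=1$. It misses $E_Z$ and any given subset of codimension $2$, so we can regard it as a curve on $X$. Let $T$ be the transform on $X$ of the pull-back of a general very ample divisor on $B$. It is mobile and $T\cdot\ell=0$. The $T$-MMP gives a small modification $X_1$ of $X$ on which $T$ is semiample. The resulting fibration
\[
f_1\colon X_1\longrightarrow B_1
\]
contracts $\ell$, so it is birationally equivalent to $f$.

The threefold $X_1$ is admissible, and it is terminal because the pair $(X,|-K_X|)$ is terminal. By the choice of $p$, the map $X\dashrightarrow X_1$ is an isomorphism near $p$, the morphism $f_1$ is smooth at $p$, and $B_1$ is smooth at $f_1(p)$. We identify divisors on $X$ and on $X_1$. If $\dim B=1$, then every horizontal divisor on $Z$ is a divisor on $X_1$. So in this case the generic fiber of $f_1$ has a birational morphism onto that of $f$.

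\subsection{Case: $\dim B=2$ and $E_Z$ is horizontal}
The divisor $-K_Z-E_Z$ is big, so $E_Z\cdot\ell=1$ for a general fiber $\ell$. Hence $Z$ is birational to $E\times\PP^1$, a contradiction.

\subsection{Case: $\dim B=2$ and $E_Z$ is not horizontal}
By Proposition~\ref{prop:conic}(i) applied to $f_1$, there are no rational sections. So the horizontal part of $G_Z$ is a prime divisor $N$ of degree $2$ over $B$. All sections in $\Lambda_3$ vanish on $N$. Put $L:=-K_{X_1}-N$. The members of $|L|$ are vertical and $h^0(L)\ge n$. By \ref{ss:nopencil} the system $|L|$ maps $X$ onto a surface.

Ratios of sections of $L$ are functions on $B_1$. So a triple point at $p$ imposes at most $6$ conditions on $|L|$, and there is $L_0\in|L|$ with $\mult_pL_0\ge3$. For every $N'\in|N|$ the divisor $N'+L_0$ comes from $\Lambda_3$, so it contains $N$. As $L_0$ is vertical, $N'=N$. Thus $h^0(N)=1$, and $p\notin N$ by the choice of $p$.

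It follows that $\Lambda_3$ is identified with the space of sections of $L$ having a triple point at $p$. Therefore $h^0(L)\ge n+3\ge13$. By Proposition~\ref{prop:conic}(ii) and Lemma~\ref{lem:surf2}, over $\bar\kk$ the system $|L|$ has a subsystem with $h^0\ge n$ composed with a pencil. This contradicts \ref{ss:nopencil}.

\medskip
In the remaining cases $\dim B=1$. By \ref{ss:nopencil} and Lemma~\ref{lem:fiber}, the generic fiber of $f$ is a quadric $Q$ without $\KK$-points. The horizontal part of $G_Z$ is a prime divisor $N$ cutting out a plane section of $Q$.

\subsection{Case: $\dim B=1$ and $N=E_Z$}
The map $f$ induces a pencil of curves on $E\simeq\PP^2$. Its generic member is birational to a conic without $\KK$-points. So a general member $C$ is geometrically irreducible of degree $\ge2$. Taking leading terms at $p$, we regard $\Lambda_j/\Lambda_{j+1}$ as a space of forms of degree $j$ on $E$. On the other hand, $\Lambda_j$ embeds into $H^0(Q,\OO(4-j))$.

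Hence $\Lambda_5=0$. Ratios of elements of $\Lambda_4$ lie in $\KK$. So the mobile part of the system of quartics $\Lambda_4/\Lambda_5$ consists of at most two members of our pencil, and $\dim\Lambda_4\le3$. The restrictions to $C$ of the cubic forms in $\Lambda_3/\Lambda_4$ span a space of dimension $\le3$, because their ratios are ratios of linear forms on a plane conic. The cubic forms vanishing on $C$ also span a space of dimension $\le3$. Altogether $n\le3+3+3$, contrary to \eqref{eq:n}.

\subsection{Case: $\dim B=1$ and $N\ne E_Z$}
Here $E_Z$ is not horizontal, and all sections in $\Lambda_3$ vanish on $N$. We apply Lemma~\ref{lem:quadric} to $f_1$ and use its notation. Let $F_p$ be the fiber through $p$. Since $h^0(L)\ge n\ge10$, we have $e_1\ge2$. Note that if $s=4$ and $e_4\ge0$, then $|L|$ defines a birational map. In that case being singular at $p$ imposes $4$ conditions on $|L|$.

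Assume that $h^0(N)=1$. Then $p\notin N$, and $\Lambda_3$ is the space of sections of $L$ with a triple point at $p$. Take $L'\in|L-2F|$ not passing through $p$. The divisors
\[
L'+2F,\qquad L'+F+F_p,\qquad L'+2F_p
\]
have multiplicities $0$, $1$, $2$ at $p$. Hence $h^0(L)\ge n+3\ge13$, which forces $s=4$ and $e_4\ge0$. So being singular at $p$ imposes $4$ conditions, and the divisor $L'+2F_p$ shows that a triple point imposes at least $5$. Thus $h^0(L)\ge15$, contrary to Lemma~\ref{lem:quadric}.

Assume that $h^0(N)\ge2$. Then all $e_i\le2$. Hence $10\le h^0(L)\le12$, $s=4$, $e_4\ge0$, and $e_1=e_2=2$. In particular $\dim|L-2F|\ge1$, so there is $A\in|L-2F|$ with $\mult_pA=1$. Take $N'\in|N|$ different from $N$. The anticanonical divisor $N'+A+2F_p$ has multiplicity $\ge3$ at $p$, so it contains $N$. Therefore $N\le A$ and $\mult_pN\le1$. Consequently the sections of $L$ that come from $\Lambda_3$ are singular at $p$, and $n\le12-4$. This contradicts \eqref{eq:n} and completes the proof.
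\end{proof}

\section{The general case}\label{sec:gen}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \ref{ss:field} we may assume that $X$ satisfies $(*)$. We may also assume that it is terminal and $\QQ$-factorial. Let $\MM$ be the mobile part of $|-K_X|$, so that $h^0(\MM)\ge20$. By Proposition~\ref{prop:pencil} it is not composed with a pencil.

\subsection{Case: $|-K_X|=\MM$ and the pair $(X,\MM)$ is canonical}
The exceptional divisors with discrepancy $0$ with respect to $(X,\MM)$ are finite in number, since they all appear on a resolution of the base locus. Let $W\to X$ extract all of them. Then $(W,\MM_W)$ is terminal and $\MM_W\sim-K_W$. Hence $W$ is Gorenstein by Lemma~\ref{lem:Kaw}, and $\MM_W$ has no base curves, so $-K_W$ is nef. If it is big, then $W$ is rational by Proposition~\ref{prop:Gor}.

Otherwise $\MM_W^3=0$, so $\MM_W$ has no base points. It defines a fibration $f\colon W\to B$ onto a surface, and $\MM_W=f^*\LL$. By \cite[Theorem 0.2]{Am} there is a klt pair $(B,\Delta)$ with $K_B+\Delta\qq-\LL$. Lemma~\ref{lem:surf2} now gives, over $\bar\kk$, a subsystem of $\MM$ with $h^0\ge17$ composed with a pencil. This contradicts Proposition~\ref{prop:pencil}.

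\subsection{Case: $|-K_X|$ has a fixed component or $(X,\MM)$ is not canonical}
If there is a fixed component, put $W:=X$. Otherwise let $c<1$ be the canonical threshold of $(X,\MM)$, and let $W\to X$ extract a divisor computing it. The boundary $c\MM+\frac{1-c}m|-mK_X|$ shows that $W$ is admissible. In both cases $-K_W\sim\MM_W+G$ with $G$ effective and non-zero. Apply Proposition~\ref{prop:constr}(i) with $\HH=\MM_W$, and suppose that the resulting Mori fiber space $Z\to B$ is not rational.

By Lemma~\ref{lem:Kaw} and Proposition~\ref{prop:Fano}, $B$ is not a point. If $\dim B=1$, then Lemmas~\ref{lem:fiber} and~\ref{lem:quadric} give $h^0(\MM)\le14$, which is false. Let $\dim B=2$. Since $h^0(-K_Z)\ge h^0(\MM)\ge20$, there are no rational sections by Proposition~\ref{prop:conic}(i). So the horizontal part of $G'$ is a prime divisor of degree $2$ over $B$, and $\MM_Z$ is vertical. By Proposition~\ref{prop:conic}(ii) and Lemma~\ref{lem:surf2}, we again get a subsystem of $\MM$ with $h^0\ge17$ composed with a pencil. This contradicts Proposition~\ref{prop:pencil}, and the theorem is proved.
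\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) The generic fiber is rationally connected. So its $\CC(C)$-points are Zariski dense by \cite{GHS} and \cite[IV.6.10]{Ko}, and Theorem~\ref{thm:main} applies.

(ii) Let $V$ be a faithful representation of the group $\mathrm{G}$ acting on $X$. The twist of $X$ by the extension $\CC(V)/\CC(V)^{\mathrm G}$ has a smooth rational point coming from the fixed point. So this twist is rational. It follows that $X\times V$ is equivariantly birational to $\mathbb A^3\times V$, with trivial action on $\mathbb A^3$. By the no-name lemma, $X\times V$ is also equivariantly birational to $X\times\mathbb A^{\dim V}$, with trivial action on the second factor.
\end{proof}

Finally, we show that the hypotheses of Theorem~\ref{thm:main} are needed.

\begin{examples}\label{ex}
(i) The real threefold in $\PP^5$ given by
\[
x_1^2+x_2^2+x_3^2+x_4^2+x_5^2=x_0^2,\qquad x_1^2=x_2^2+2x_3^2+3x_4^2+4x_5^2
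\]
is a smooth Fano threefold of degree $32$ and genus $17$. Its real locus has two connected components, distinguished by the sign of $x_1/x_0$. So it is not rational (cf.\ \cite{HT}).

(ii) The cone over an anticanonically embedded non-trivial Severi--Brauer surface is a canonical Gorenstein Fano threefold of genus $37$. Its vertex is a $\kk$-point, but it is not rational.

(iii) Let $S$ be a real del Pezzo surface with disconnected real locus. The projective cone over $S$ polarized by $-mK_S$ is a klt Fano threefold with smooth real points. It is birational to $S\times\PP^1$, so it is not rational, and its genus tends to infinity with $m$.
\end{examples}

\end{document}
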